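\documentclass[english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\bg}{\mathbf{g}}

\begin{document}

\title[Reeb periods]{Recovering the Reeb periods from the spectrum of a contact sub-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The periods of the Reeb flow on a contact three-manifold are conjectured to be generically determined by the spectrum of the sub-Laplacian. We prove that this holds almost surely after a small Gaussian conformal perturbation, with lacunary covariance, of an arbitrary smooth structure. The periods are given by an explicit formula in the nearly double eigenvalues. We also prove the conjecture for isospectral deformations between structures with generic Reeb flows.
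\end{abstract}

\maketitle

\section{Introduction}

The Laplace spectrum of a generic Riemannian manifold determines the lengths of its closed geodesics \cite{CdV73,DG}. For the sub-Laplacian of a contact three-manifold, most eigenfunctions concentrate on the characteristic cone, and the dynamics that governs them is the Reeb flow \cite{CHT18}. Colin de Verdi\`ere, Hillairet and Tr\'elat \cite{CHT15} accordingly conjectured that the Reeb periods are spectral invariants. In \cite[Sec. 14]{CdV24} the conjecture is stated for generic structures. We prove it here in the smooth category, with genericity understood in the sense of measure.

Let $X$ be a closed, connected three-manifold. A \emph{structure} $\bg=(H,g,\mu)$ on $X$ consists of an oriented contact plane field $H$, a metric $g$ on $H$ and a positive density $\mu$, all smooth. We denote by $\mathcal M$ the space of structures in the $C^\infty$ topology, with $X$ running through the countably many diffeomorphism types. The sub-Laplacian $\Delta$ is the operator on $L^2(X,\mu)$ with quadratic form $\int|du|_H|_g^2\,d\mu$. It has discrete spectrum $0=\lambda_0<\lambda_1\le\lambda_2\le\ldots$.

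Let $a$ be the contact form with $\ker a=H$ for which $da|_H$ is the area form of $g$. Its Reeb vector field and flow are denoted $R$ and $\Phi_t$. A closed, possibly iterated, Reeb orbit $\gamma$ has a period $T_\gamma$, a primitive period $T_\gamma^\#$ and a linearized return map $P_\gamma$ on $H$. It is non-degenerate if $\det(1-P_\gamma)\neq0$. We call the Reeb flow \emph{simple} if its closed orbits are non-degenerate and have distinct periods. In this case we set
\begin{equation}\label{eq:A}
\mathcal A(t)\coloneqq\begin{cases}\dfrac{T_\gamma^\#}{2\pi\sqrt{|\det(1-P_\gamma)|}}; & t=T_\gamma,\\[2mm] 0; & t>0\text{ is not a period.}\end{cases}
\end{equation}

Next we describe the random perturbations. For $f\in C^\infty(X;\mathbb R)$ put $e^f\bg\coloneqq(H,e^fg,e^{2f}\mu)$. The contact form of this structure is $e^fa$. In particular, if $\mu$ is the Popp density $|a\wedge da|$ of $g$, then $e^{2f}\mu$ is that of $e^fg$. Let $G=g\oplus a^2$ be the Riemannian metric on $TX=H\oplus\mathbb RR$. Choose a real orthonormal eigenbasis $\Delta_Ge_k=\nu_k^2e_k$ of its Laplacian, and let
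\[
\Xi_\Lambda\coloneqq\sum_{\nu_k\le\Lambda}\xi_ke_k
\]
be white noise cut off at frequency $\Lambda$, the $\xi_k$ being independent standard Gaussians. Given a sequence with $h_0=\frac12$ and $0<h_n\le h_{n-1}^3$, define
\begin{equation}\label{eq:f}
f\coloneqq\sum_{n\ge1}\phi_n,\qquad\phi_n\coloneqq h_n^{8n}\,\Xi_{0.6/h_n}+h_n^{12n}\,\Xi_{1/h_n},
\end{equation}
where all the noises are independent. In law $f=\sum w_k\xi_ke_k$, with positive, non-increasing and rapidly decaying weights $w_k$. This law is thus a Gaussian measure of full support on $C^\infty(X;\mathbb R)$. A statement is said to hold for \emph{sufficiently lacunary} sequences if there are positive functions $\Theta_n$ such that it holds whenever $h_n\le\Theta_n(h_{n-1})$ for all $n$.

Finally fix $\psi\in C_c^\infty(0.99,1.01)$ with $\int\psi=1$, and let
\begin{equation}\label{eq:E}
\mathcal E_n\coloneqq\left\{j\,\middle|\,|\lambda_j-\lambda_k|\le h_n^{14n}\text{ for some }k\ne j\right\}
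\end{equation}
index the nearly double eigenvalues. Our main result is the following.

\begin{thm}\label{thm:main}
Let $\mathcal K\subset\mathcal M$ be a countable union of compact sets, and let $(h_n)$ be sufficiently lacunary, depending only on $\mathcal K$. Then for every $\bg\in\mathcal K$ and almost every $f$ with $\sup|f|<\frac1{100}$, the structure $e^f\bg$ has a simple Reeb flow and its eigenvalues satisfy
\begin{equation}\label{eq:main}
\lim_{n\to\infty}\frac{h_n}{2}\Bigg|\sum_{j\in\mathcal E_n}\psi(h_n\lambda_j)e^{-it\lambda_j}\Bigg|=\mathcal A(t),\qquad\forall t>0.
\end{equation}
Here $\mathcal A$ is the function \eqref{eq:A} of the Reeb flow of $e^f\bg$.
\end{thm}

Let $\mathcal G\subset\mathcal M$ be the set of structures with simple Reeb flow that satisfy \eqref{eq:main} for the chosen sequence. The left hand side of \eqref{eq:main} involves only the eigenvalues. Hence \emph{any two isospectral members of $\mathcal G$ have the same Reeb periods}, even if they live on different manifolds. They also have the same primitive periods and the same determinants $|\det(1-P_\gamma)|$. We point out two choices of $\mathcal K$.
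\begin{enumerate}
\item One may take all structures of all Gevrey classes, together with any countably many compact families of smooth structures. One formula then serves for the perturbations of all of them.
\item Every Borel probability measure on the Polish space $\mathcal M$ is carried by a countable union of compact sets. Thus a random smooth structure with an arbitrary law lies almost surely in $\mathcal G$ after the perturbation \eqref{eq:f}, conditioned to be small.
\end{enumerate}

Our second result involves no randomness. It gives a rigidity statement for the periods of the kind suggested in \cite[Sec. 1]{CdV22}.

\begin{thm}\label{thm:def}
Let $\bg_s$, $s\in[0,1]$, be a continuous path in $\mathcal M$ along which the spectrum is constant. If the Reeb flow of $\bg_0$ is simple, then each of its periods is a Reeb period of every $\bg_s$. If the Reeb flow of $\bg_1$ is simple as well, then $\bg_0$ and $\bg_1$ have the same function $\mathcal A$, and hence the same Reeb periods.
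\end{thm}

We stress that Theorem \ref{thm:main} concerns the measures \eqref{eq:f}. We do not show that the periods are determined on a residual subset of $\mathcal M$, and the question for arbitrary isospectral pairs remains open.

The conjecture was confirmed for irregular K-contact structures by Bellini \cite{Bel}, who expressed the first two heat invariants through the two primitive periods. For general structures, two heuristic arguments are given in \cite{CdV24}. The first combines Melrose's wave trace formula \cite{Mel} with the closed geodesics that spiral around a Reeb orbit \cite{CdV22}. Its difficulty is to recognize these geodesics in the length spectrum. The second splits most of the spectrum into Landau levels, each described by a Toeplitz operator to which the trace formula of Boutet de Monvel and Guillemin \cite{BdMG} applies. Its difficulty is that an eigenvalue does not come labelled by its level, while the traces of all the levels together are singular on a dense set.

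Our proof supplies the label for the lowest level. An eigenfunction of the $l$-th level with eigenvalue $\lambda$ oscillates along $R$ with frequency $\pm\lambda/(2l+1)$. The two signs are exchanged by complex conjugation and give a nearly double eigenvalue, as in Arnold's discussion of quasimodes \cite{Arn}. Splitting this doublet to first order requires a perturbation of frequency $2\lambda/(2l+1)$. Noise of frequency at most $\lambda$ therefore separates all eigenvalues except the doublets with $l=0$. This is the role of the second summand of $\phi_n$. The first summand rules out accidental resonances between the lowest level and the rest of the spectrum. The splitting estimate is a quantitative form of the argument for generic simplicity of eigenvalues, cf. \cite{Uhl}. Theorem \ref{thm:def} uses the idea of Popov and Topalov \cite{PT} that a continuous family of quasimodes cannot cross the gaps of a fixed spectrum, which we apply to a whole Landau level.

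Section \ref{sec:prelim} recalls the Heisenberg and semiclassical calculi. In Section \ref{sec:landau} we construct the projector on the lowest level and locate its frequencies. The corresponding trace formula is proved in Section \ref{sec:trace}. Section \ref{sec:split} contains the main step, the identification of the nearly double eigenvalues. The two theorems are deduced in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

Except in Section \ref{sec:split}, we identify $L^2(X,\mu)$ with $L^2(X,|a\wedge da|)$ by multiplication with a positive function. Then $\Delta$ is a real operator, $D\coloneqq-iR$ is self-adjoint and $e^{itD}u=u\circ\Phi_t$. We write $A_t\coloneqq e^{itD}Ae^{-itD}$, and $A\equiv B$ if $A-B$ is smoothing.

\subsection{The Heisenberg group}

For $y\in X$ let $\omega=da|_{H_y}$, and let $\mathbb H_y=\mathbb R\times H_y$ be the group with product
\[
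(z_0,z')(w_0,w')=\left(z_0+w_0-\tfrac12\omega(z',w'),\,z'+w'\right).
\]
The variables $z_0$ and $z'$ have weights $2$ and $1$. Darboux's theorem gives charts $\kappa_y:(\mathbb H_y,0)\to(X,y)$, smooth in $y$, with differential $(z_0,z')\mapsto z_0R+z'$ at the origin and
\[
\kappa_y^*a=dz_0+\tfrac12\omega(z',dz').
\]
This form is left invariant, and $R=\partial_{z_0}$ in the chart. A local diffeomorphism that fixes $0$ and preserves the form commutes with $\partial_{z_0}$. It is therefore of the type
\begin{equation}\label{eq:strict}
(z_0,z')\mapsto\left(z_0+O(|z'|^3),\,Lz'+O(|z'|^2)\right),\qquad L\text{ symplectic}.
\end{equation}

In oriented orthonormal coordinates on $H_y$, the model operator is
\[
\Delta_{\mathbb H}=-\left(\partial_{z_1}+\tfrac12z_2\partial_{z_0}\right)^2-\left(\partial_{z_2}-\tfrac12z_1\partial_{z_0}\right)^2.
\]
Let $\rho=\rho_y$ be the Schr\"odinger representation, with $\rho(z_0,0)=e^{iz_0}$, and abbreviate $\rho(w)=\rho(0,w)$. It sends $D$ to $1$ and $\Delta_{\mathbb H}$ to a harmonic oscillator $\mathsf H$ with simple eigenvalues $1,3,5,\ldots$. The projector $\mathsf p=\mathsf p_y$ on the ground state satisfies $\tr(\mathsf p\rho(w))=e^{-|w|^2/4}$. If $P$ is symplectic and $\det(1-P)\ne0$, the operator
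\begin{equation}\label{eq:meta}
\mathsf M(P)\coloneqq\frac{\sqrt{|\det(1-P)|}}{2\pi}\int\rho(Pv)\rho(-v)\,dv
\end{equation}
is unitary and $\mathsf M(P)\rho(w)=\rho(Pw)\mathsf M(P)$; see \cite[Ch. 7]{dG}.

\subsection{The Heisenberg calculus}

We refer to \cite{BG,Pon} for the following. An operator in $\Psi_H^k$ has a kernel $K$ that is smooth off the diagonal. The function $K(\kappa_y(z),y)$ has an expansion, in increasing order of regularity, whose terms have Fourier transforms in $z$ that are smooth away from $0$ and homogeneous of weighted degrees $k,k-1,\ldots$.
\begin{enumerate}
\item The classes $\Psi_H^k$ form an asymptotically complete filtered $*$-algebra, in which leading terms multiply by convolution on $\mathbb H_y$. One has $\Delta,D\in\Psi_H^2$. An element of $\Psi_H^k$ maps $W^{s+k}$ to $W^s$, where $W^s=\operatorname{Dom}(1+\Delta)^{s/2}$. For $s\ge0$, the space $W^s$ embeds in the Sobolev space of order $s/2$.
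\item The calculus is invariant under contact diffeomorphisms. Thus $A_t$ is a smooth family in $\Psi_H^k$ for $A\in\Psi_H^k$, and $[D,A]\in\Psi_H^k$.
\item An operator $A\in\Psi_H^k$ has a parametrix in $\Psi_H^{-k}$ if the leading terms of $A$ and $A^*$ are injective on the smooth vectors of every non-trivial irreducible unitary representation of every $\mathbb H_y$ \cite[Sec. 3.3]{Pon}.
\end{enumerate}

Let $\tau$ be the variable dual to $z_0$. The operators all of whose terms are supported in $\{\tau\ge0\}$ form the Hermite ideal $\mathcal I^k\subset\Psi_H^k$, cf. \cite{EM}. It is a two sided $*$-ideal, invariant under the Reeb flow. Indeed, the terms of a product, an adjoint or a coordinate change are formed by convolutions, derivatives, multiplication by monomials and linear automorphisms fixing $\tau$, all of which respect the support condition. The kernel of $A\in\mathcal I^k$ has the form
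\begin{equation}\label{eq:kernel}
K(\kappa_y(z),y)\sim\sum_{j\ge0}\frac1{2\pi}\int_1^\infty e^{i\tau z_0}\tau^{1+(k-j)/2}c_j\left(y,\sqrt\tau z'\right)d\tau,\qquad c_j(y,\cdot)\in\mathcal S(H_y).
\end{equation}
Its principal symbol is $\sigma(A)=\int c_0(y,w)\rho(-w)\,dw$, and conversely
\begin{equation}\label{eq:inv}
e^{iz_0}c_0(y,z')=\frac1{2\pi}\tr\left[\rho(z)\sigma(A)\right].
\end{equation}
The symbol is multiplicative, vanishes exactly on $\mathcal I^{k-1}$, and may be any smooth family of operators with Schwartz kernels. Moreover
\begin{equation}\label{eq:conj}
\sigma(A_t)_y=\mathsf M_t^{-1}\sigma(A)_{\Phi_ty}\mathsf M_t
\end{equation}
for any unitary $\mathsf M_t$ with $\mathsf M_t\rho_y(w)=\rho_{\Phi_ty}(d\Phi_tw)\mathsf M_t$.

By Gray's theorem, nearby structures may be assumed to share the same $H$. The operations of the calculus are continuous in its Fr\'echet topology, and asymptotic sums may be formed simultaneously for a compact family. All constructions and estimates below are therefore \emph{uniform on compact subsets of $\mathcal M$}.

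\subsection{Semiclassical localization}

By (1), if $u$ is a combination of eigenfunctions with eigenvalues at most $2/h$, and the $Y_i$ are sections of $H$, then
\begin{equation}\label{eq:bern}
\|h^{k/2}Y_1\cdots Y_ku\|_{L^\infty}\le C_kh^{-2}\|u\|.
\end{equation}
In particular there are $O(h^{-4})$ such eigenvalues.

We consider $h$-dependent functions that are polynomially bounded in each Sobolev norm. Such a function is \emph{negligible} if it is $O(h^\infty)$ in $L^2$, and hence in $C^\infty$. It is \emph{localized in} a compact interval $J$ if its semiclassical wavefront set \cite{Zw}, taken in the fibre compactification of $T^*X$, lies in $\{\tau a_x\,|\,x\in X,\ \tau\in J\}$. Differential operators preserve localization. If $u,v$ are localized in $J,J'$, then $u\bar v$ is localized in $J-J'$.

Fix an even $\vartheta\in C_c^\infty(\mathbb R)$, with small support and equal to $1$ near $0$. For $\chi$ with $\chi'\in C_c^\infty(\mathbb R)$ put
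\begin{equation}\label{eq:avg}
\chi_h(D)u\coloneqq\frac1{2\pi}\int\vartheta(hs)\hat\chi(s)\,u\circ\Phi_{hs}\,ds.
\end{equation}
This is a function of $D$ that differs from $\chi(hD)$ by $O(h^\infty)$ on $L^2$. In a Darboux chart it is a Fourier multiplier in $z_0$. Hence, if $u$ is localized in $J$, then $\chi_h(D)u$ is negligible for all $\chi$ vanishing near $J$. The converse holds when $(\Delta-\lambda)u$ is negligible for some $\lambda=O(1/h)$, because $h^2\Delta$ is elliptic away from the line bundle $\mathbb Ra$.

\section{The lowest Landau level}\label{sec:landau}

Versions of the next proposition appear in \cite{CdV24}, for trivial $H$, and in \cite{Ben}, in a semiclassical calculus. We follow the usual iteration for adiabatic projectors, cf. \cite{Sj}.

\begin{prop}\label{prop:proj}
There is a self-adjoint $\Pi\in\mathcal I^0$ with
\[
\sigma(\Pi)=\mathsf p,\qquad\Pi^2\equiv\Pi,\qquad[\Delta,\Pi]\equiv0.
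\]
Furthermore $B\coloneqq(\Delta-D)\Pi$ lies in $\mathcal I^0$.
\end{prop}

\begin{proof}
Suppose that $\Pi$ is self-adjoint with symbol $\mathsf p$, and that $\Pi^2-\Pi\in\mathcal I^{-k}$, $[\Delta,\Pi]\in\mathcal I^{2-k}$. For $k=1$ the last two conditions are automatic. Replacing $\Pi$ by $3\Pi^2-2\Pi^3$ changes it by an element of $\mathcal I^{-k}$ and gives $\Pi^2-\Pi\in\mathcal I^{-2k}$. The Leibniz rule for $[\Delta,\Pi^2]$ then shows that the symbol $s=-s^*$ of $[\Delta,\Pi]$ satisfies $s=s\mathsf p+\mathsf ps$. Hence
\[
b\coloneqq-(\mathsf H-1)^{-1}s\mathsf p+\mathsf ps(\mathsf H-1)^{-1}
\]
is well defined and self-adjoint, with $[\mathsf H,b]=-s$ and $b=b\mathsf p+\mathsf pb$. Adding to $\Pi$ a self-adjoint element of $\mathcal I^{-k}$ with symbol $b$ raises $k$ by one. An asymptotic sum gives the required $\Pi$.

Since $(\mathsf H-1)\mathsf p=0$, we have $B\in\mathcal I^1$. Its symbol $b_1$ of order one equals $\mathsf pb_1\mathsf p$, because $B\Pi\equiv B$ and $\Pi B\equiv B+[D,\Pi]\Pi$. In the chart $\kappa_y$, expand $\Delta-D=L_2+L_1+\ldots$ into weighted homogeneous operators. The operator $L_2=\Delta_{\mathbb H}-D$, applied to the second term of the kernel of $\Pi$, contributes to $b_1$ a left multiple of $\mathsf H-1$. This is annihilated by $\mathsf p$. The operator $L_1$ is odd under $z'\mapsto-z'$, while the first term of the kernel is even. They contribute $\int c(w)\rho(-w)\,dw$ with $c$ odd, whose trace against $\mathsf p$ is zero. Thus $b_1=0$.
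\end{proof}

Let $\mathsf E$ be the spectral projector of $\Delta$ for a set of eigenvalues of size comparable to $1/h$, at distance at least $h^N$ from the rest of the spectrum. For orthonormal eigenfunctions $\varphi_j$ one has $(\lambda_k-\lambda_j)\langle\Pi\varphi_j,\varphi_k\rangle=\langle[\Delta,\Pi]\varphi_j,\varphi_k\rangle$. The right side decays rapidly in $\lambda_j$ and $\lambda_k$. For each fixed $N$ we therefore get
\begin{equation}\label{eq:cluster}
[\mathsf E,\Pi]=O(h^\infty).
\end{equation}

We next locate the frequencies. The complex conjugate of $\Pi$ is denoted $\bar\Pi$.

\begin{lem}\label{lem:loc}
Let $\varphi$ be a normalized eigenfunction whose eigenvalue satisfies $E\coloneqq h\lambda\in[0.98,1.02]$. Then $\Pi\varphi$, $\bar\Pi\varphi$ and $(1-\Pi-\bar\Pi)\varphi$ are localized in $[0.98,1.02]$, $[-1.02,-0.98]$ and $[-0.34,0.34]$ respectively.
\end{lem}

\begin{proof}
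Modulo negligible terms, $u=\Pi\varphi$ satisfies $(\Delta-\lambda)u=0$ and $(D-\lambda)u=-Bu$. For $A\in\Psi_H^0$ this gives $(D-\lambda)Au=([D,A]-AB)u$. By induction $(hD-E)^Nu=O(h^N)$, which proves the first assertion. The second follows by conjugation.

Now let $v=(1-\Pi)\varphi$, so that $(h\Delta-E)v$ and $\Pi v$ are negligible. By the first two assertions and conjugation, it suffices to show that $\chi_h(D)v$ is negligible when $\spt\chi\subset[0.34+\delta,\infty)$, $\delta>0$. Choose $\beta\in(1,3)$ with $\beta(0.34+\delta)\ge1.02+\delta$ and consider
\[
S=\Delta-\beta D+3\Pi\Delta\Pi .
\]
Its leading term is $\mathsf H-\beta+3\mathsf p$ in $\rho$, is $\mathsf H+\beta$ in the conjugate representation, and is that of $\Delta$ in the one dimensional ones. All of these are positive. By (3), $S+s(1+\Delta)$ has a parametrix for each $s\ge0$. So $(1+\Delta)^{-1/2}S(1+\Delta)^{-1/2}$ has positive essential spectrum, and $S$ is bounded below. For $w=\chi_h(D)v$ we obtain
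\[
\delta\|w\|^2\le\langle(h\Delta-E)w,w\rangle+3\langle h\Delta\Pi w,\Pi w\rangle+Ch\|w\|^2+O(h^\infty).
\]
In terms of the norm $\|w\|_h\coloneqq\|w\|+\|h\Delta w\|$, this yields
\begin{equation}\label{eq:ell}
\|w\|_h\le C\|(h\Delta-E)w\|+C\|\Pi w\|+O(h^\infty).
\end{equation}
Let $A$ be $h\Delta$ or $\Pi$. A Taylor expansion of $A_{hs}$ in \eqref{eq:avg} gives
\[
[\chi_h(D),A]v=\sum_{j=1}^{N-1}\frac{h^j}{j!}\left(\operatorname{ad}_D^jA\right)(\chi^{(j)})_h(D)v+O_{L^2}(h^N).
\]
By (2), $\operatorname{ad}_D^jA$ is uniformly bounded from the norm $\|\cdot\|_h$ to $L^2$. The case $N=1$ and \eqref{eq:ell} give $\|w\|_h=O(h)$. If $\|\chi_h(D)v\|_h=O(h^m)$ for all $\chi$ with the above support, the same two formulas give $O(h^{m+1})$. This completes the proof.
\end{proof}

\section{Trace asymptotics}\label{sec:trace}

This section proves the trace formula of \cite{BdMG} for the lowest level, in the uniform version that we need. We begin with the propagator.

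\begin{lem}\label{lem:prop}
One has $e^{-it\Delta}\Pi\equiv e^{-itD}Q(t)$ for a smooth family $Q(t)\in\mathcal I^0$.
\end{lem}

\begin{proof}
We solve $i\dot Q\equiv B_tQ$, $Q(0)=\Pi$, order by order. Each step is a linear differential equation $i\dot q=\sigma(B_t)q+r(t)$ for a symbol. Its solution has a Schwartz kernel since $\sigma(B_t)$, $r(t)$ and $q(0)$ do. Then $U=e^{-itD}Q$ satisfies
\[
i\dot U\equiv(D+B)U=\left(D(1-\Pi)+\Delta\Pi\right)U.
\]
It follows that $W=(1-\Pi)U$ solves $i\dot W\equiv(D+[D,\Pi])W$ with $W(0)\equiv0$. The leading symbol of $e^{itD}W$, at any order, thus solves a homogeneous linear equation with zero initial value. Hence $W\equiv0$ and $i\dot U\equiv\Delta U$. Duhamel's formula gives the result.
\end{proof}

Below $\check\theta(x)=\frac1{2\pi}\int e^{ixt}\theta(t)\,dt$.

\begin{prop}\label{prop:trace}
Let $\theta\in C_c^\infty(0,\infty)$, and suppose that the Reeb orbits with period in $\spt\theta$ are non-degenerate. There are constants $\epsilon_\gamma$ of modulus one such that
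\begin{equation}\label{eq:trace}
\tr\left[\Pi\,\check\theta(\lambda-\Delta)\right]=\sum_\gamma\frac{\epsilon_\gamma T_\gamma^\#\,\theta(T_\gamma)}{2\pi\sqrt{|\det(1-P_\gamma)|}}e^{i\lambda T_\gamma}+O(\lambda^{-1/2}),\qquad\lambda\to+\infty.
\end{equation}
The estimate is uniform on compact sets of structures satisfying the hypothesis.
\end{prop}

\begin{proof}
Up to $O(\lambda^{-\infty})$, the trace is
\[
\frac1{2\pi}\iint\theta(t)e^{i\lambda t}Q(t)(\Phi_{-t}y,y)\,dy\,dt.
\]
The kernel is smooth unless $\Phi_ty=y$. We may thus restrict to $t$ near a period $T=T_\gamma$ and $y=\kappa_p(0,v)$, with $p\in\gamma$ and $v\in H_p$ small. Let $P=d\Phi_T|_{H_p}$, and define a quadratic form $q$ by
\[
(0,v)^{-1}(0,P^{-1}v)=\left(q(v),(P^{-1}-1)v\right).
\]
Apply \eqref{eq:strict} to $\Phi_{-T}$, and to the transition between $\kappa_y$ and the left translate of $\kappa_p$ by $(0,v)$. This gives $\kappa_y^{-1}(\Phi_{-t}y)=(T(y)-t,\zeta(y))$, where
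\[
T(y)=T+q(v)+O(|v|^3),\qquad\zeta(y)=(P^{-1}-1)v+O(|v|^2).
\]
Insert the expansion \eqref{eq:kernel} of $Q(t)$, with leading coefficient $c_0(t,y,\cdot)$. Stationary phase in $(t,\tau)$ leaves the integral over $y$ of
\[
\frac\lambda{2\pi}\theta(T(y))e^{i\lambda T(y)}c_0\left(T(y),y,\sqrt\lambda\zeta(y)\right)+O\left(\lambda^{1/2}\langle\sqrt\lambda\zeta(y)\rangle^{-\infty}\right).
\]
By non-degeneracy $|\zeta(y)|\ge c|v|$. On rescaling $v$ by $\lambda^{-1/2}$ we obtain
\[
\frac{\theta(T)e^{i\lambda T}}{2\pi}\int_\gamma dp\int_{H_p}e^{iq(v)}c_0\left(T,p,(P^{-1}-1)v\right)dv+O(\lambda^{-1/2}),
\]
where $p$ runs once through the primitive orbit. By \eqref{eq:inv}, \eqref{eq:meta} and the substitution $v\mapsto-Pv$, the inner integral equals $|\det(1-P)|^{-1/2}\epsilon(p)$, with
\[
\epsilon(p)\coloneqq\tr\left[\mathsf M(P)\,\sigma(Q(T))_p\right].
\]

It remains to show that $\epsilon$ is constant and has modulus one. Lemma \ref{lem:prop} gives $\Pi_TQ(T)\Pi\equiv Q(T)$ and $Q(t)^*Q(t)\equiv\Pi$. By \eqref{eq:conj} these imply $\mathsf M(P)\sigma(Q(T))_p=\epsilon(p)\mathsf p$ and $|\epsilon(p)|=1$. The group law gives $Q(T)_sQ(s)\equiv Q(s)_TQ(T)$. Take symbols at $p$ and multiply on the left by $\mathsf M(P)$. As $\mathsf M_s$ intertwines the operators \eqref{eq:meta} at $p$ and $\Phi_sp$, the result is
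\[
\epsilon(\Phi_sp)\,\sigma(Q(s))_p=\epsilon(p)\,\sigma(Q(s))_p.
\]
Since $\sigma(Q(s))_p\ne0$, the function $\epsilon$ is constant along $\gamma$.
\end{proof}

Now fix $\chi\in C_c^\infty(\frac12,2)$ equal to $1$ near $[0.98,1.02]$, and define
\[
\mathcal T_h^{\bg}(t)\coloneqq\tr\left[\chi(hD)\psi(h\Delta)e^{-it\Delta}\right].
\]
This does not depend on the choice of $\Pi$, and Lemma \ref{lem:loc} shows that
\begin{equation}\label{eq:T}
\mathcal T_h^{\bg}(t)=\tr\left[\Pi\,\psi(h\Delta)e^{-it\Delta}\right]+O(h^\infty).
\end{equation}

\begin{cor}\label{cor:trace}
Let $h_n\to0$, and let $\bg_n\to\bg$ in $\mathcal M$ with $C^3$ distance $o(h_n)$. If $t>0$ is not a Reeb period of $\bg$, then $h_n\mathcal T_{h_n}^{\bg_n}(t)\to0$. If the Reeb flow of $\bg$ is simple, then $h_n|\mathcal T_{h_n}^{\bg_n}(t)|\to\mathcal A(t)$ for all $t>0$.
\end{cor}

\begin{proof}
Choose $\theta$ equal to $1$ near $t$, with no period of $\bg$ other than $t$ in its support. If $t$ is not a period, then for large $n$ the structure $\bg_n$ has no period in $\spt\theta$. If $t$ is a period of a simple flow, the implicit function theorem shows that $\bg_n$ has exactly one orbit with period in $\spt\theta$. This orbit is non-degenerate, its period is $t+o(h_n)$, and its return map converges.

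Multiply \eqref{eq:trace} for $\bg_n$ by $h\psi(h\lambda)e^{-it\lambda}$, with $h=h_n$, and integrate in $\lambda$. The modulus of the right side converges to the asserted limit. Since $\int s^ke^{-its}\check\theta(s)\,ds=\delta_{k0}$, a Taylor expansion of $\psi$ shows that the left side is $h$ times the trace in \eqref{eq:T}, up to $O(h^\infty)$.
\end{proof}

\section{Splitting of the eigenvalues}\label{sec:split}

We now study the effect of one term of \eqref{eq:f}. Throughout this section $(\bg,G)$ ranges over a compact set $\mathcal C$ of pairs, consisting of a structure and a Riemannian metric with
\begin{equation}\label{eq:norm}
0.98\le|a|_G\le1.02.
\end{equation}
The $e_k$ and $\Xi_\Lambda$ are those of $G$, and $\mathsf P_\Lambda$ is the projector on the span of the $e_k$ with $\nu_k\le\Lambda$. We work in $L^2(X,\mu)$ and transport $\Pi$ to this space, which does not affect localization. The operator $\chi_h(D)$ is still defined by \eqref{eq:avg}. The letter $C$ in an exponent denotes an absolute constant, and $h$ is small depending on $\mathcal C$.

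\subsection{A level spacing estimate}

\begin{lem}\label{lem:spacing}
Let $A(\xi)=A_0+\sum_{k=1}^d\xi_kA_k$, with Hermitian $p\times p$ matrices $A_k$ and independent standard Gaussians $\xi_k$. Suppose that $p,d,\|A_1\|,\ldots,\|A_d\|\le M$. Consider the event that $A(\xi)$ has orthonormal eigenvectors $v,v'$, with eigenvalues at distance at most $\varepsilon$, such that
\[
|\langle A_kv,v\rangle-\langle A_kv',v'\rangle|\ge\frac1M\quad\text{or}\quad|\langle A_kv,v'\rangle|\ge\frac1M
\]
for some $k\ge1$. Its probability is at most $2M^6\varepsilon$.
\end{lem}

\begin{proof}
Fix $k$ and all variables except $s=\xi_k$. It suffices to show that each alternative occurs on a set of $s$ of Lebesgue measure at most $M^5\varepsilon$. By Rellich's theorem \cite{Kato}, the eigenvalues are analytic functions of $s$. Outside a discrete set, two of these functions agree only if they are identical. There $A_k$ compresses on each eigenspace to the derivative of the eigenvalue. We may hence assume that $v,v'$ have distinct eigenvalues $\alpha<\alpha'$.

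In the first alternative, the derivative of $\alpha'-\alpha$ has modulus at least $1/M$. The equation $\alpha'(s)-\alpha(s)=x$ implies $\det(A\otimes1-1\otimes A-x)=0$. So it has at most $M^2$ solutions for almost every $x$. By the area formula, each of the at most $M^2$ pairs of eigenvalues contributes a set of measure at most $M^3\varepsilon$.

In the second alternative, let $j$ be the number of eigenvalues not exceeding $\alpha$, and $S_j(s)$ the sum of the $j$ smallest eigenvalues. The function $S_j$ is concave with $|S_j'|\le M^2$. At the points in question, second order perturbation theory gives
\[
-S_j''\ge\frac{2|\langle A_kv,v'\rangle|^2}{\alpha'-\alpha}\ge\frac2{M^2\varepsilon}.
\]
Each $j$ thus contributes a set of measure at most $M^4\varepsilon$.
\end{proof}

\subsection{Eigenfunctions on the Heisenberg group}

The next lemma will allow us to move the lowest level relative to the others, using only frequencies that are too low to couple them. The \emph{vertical spectrum} of a bounded function on $\mathbb H$ is the support in $\tau$ of its Fourier transform in $z_0$.

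\begin{lem}\label{lem:model}
Let $E\in[0.98,1.02]$, and let $u,v$ be bounded solutions of $\Delta_{\mathbb H}w=Ew$ with $v$ real. Suppose that their vertical spectra lie in $[0.98,1.02]$ and $[-0.34,0.34]$ respectively, and that the vertical spectrum of $v^2-|u|^2$ misses $(-0.58,0.58)$. Then $u=v=0$.
\end{lem}

\begin{proof}
At frequency $\tau\ne0$, the operator $\Delta_{\mathbb H}$ is the Landau Hamiltonian, which is metaplectically equivalent to $|\tau|\mathsf H\otimes1$. Unless $E=(2l+1)|\tau|$ for some $l$, its resolvent at $E$ acts on $\mathcal S(\mathbb R^2)$, smoothly in $\tau$. The vertical spectra thus lie in $\{0,\pm E,\pm E/3,\pm E/5,\ldots\}$. A bounded function whose spectrum is one point is an exponential. Therefore
\[
u=e^{iEz_0}u_0(z'),\qquad v=2\operatorname{Re}\left(e^{iEz_0/3}v_1(z')\right)+\tilde v,
\]
where $\tilde v$ has vertical spectrum in $[-E/5,E/5]$. Put $\zeta=z_1+iz_2$. The $l$-th Landau level at frequency $\tau>0$ is annihilated by $(\partial_{\bar\zeta}+\tau\zeta/4)^{l+1}$. Hence there are entire functions $F_j(\zeta)$ with
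\[
u_0=F_0\,e^{-E|\zeta|^2/4},\qquad v_1=(\bar\zeta F_1+F_2)\,e^{-E|\zeta|^2/12}.
\]
Since $E/3+E/5<0.58<2E/3$, the hypothesis on $v^2-|u|^2$ reads
\begin{equation}\label{eq:square}
v^2=|u_0|^2+2\operatorname{Re}\left(e^{2iEz_0/3}v_1^2\right).
\end{equation}

For fixed $z'$, the function $v$ extends to an entire function of $z_0$. All complex zeros of the right side of \eqref{eq:square} are thus multiple. This forces $|u_0|^2=2|v_1|^2$ wherever $v_1\ne0$. If $v_1\not\equiv0$, then on an open set
\[
e^{-E|\zeta|^2/3}=2\left|\bar\zeta F_1/F_0+F_2/F_0\right|^2.
\]
Polarizing this identity writes the kernel $e^{-E\zeta\bar\eta/3}$ as a sum of four products of a function of $\zeta$ and a function of $\bar\eta$. That is impossible, as this kernel has infinite rank.

So $v_1\equiv0$ and $v^2=|u_0|^2$. Then $v$ is independent of $z_0$ and solves the Helmholtz equation on $\mathbb R^2$. If $u_0\not\equiv0$, the zeros of $v$ are isolated and $v$ does not change sign. But its mean over the circle of radius $r$ about $z'$ is $J_0(\sqrt Er)v(z')$, and the Bessel function $J_0$ changes sign. Hence $u_0=v=0$.
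\end{proof}

\subsection{The first variation}

Choose an interval $I$ between $[0.985/h,1.015/h]$ and $[0.98/h,1.02/h]$, whose endpoints are at distance at least $h^4$ from the spectrum. Let $\mathcal V$ be the corresponding spectral subspace of $\Delta$. By \eqref{eq:cluster} and Lemma \ref{lem:loc}, $\Pi$ and $\bar\Pi$ act on $\mathcal V$ as mutually orthogonal projectors, up to $O(h^\infty)$. The compression of $\Pi-\bar\Pi$ to $\mathcal V$ therefore has eigenvalues near $1,0,-1$. It gives an orthogonal decomposition
\begin{equation}\label{eq:dec}
\mathcal V=\mathcal V_+\oplus\mathcal V_0\oplus\mathcal V_-,\qquad\overline{\mathcal V_+}=\mathcal V_-,\quad\overline{\mathcal V_0}=\mathcal V_0.
\end{equation}
The operator $\Delta$ preserves \eqref{eq:dec} up to $O(h^\infty)$. Unit vectors in the three summands are localized in $[0.98,1.02]$, $[-0.34,0.34]$ and $[-1.02,-0.98]$.

The sub-Laplacian of $e^\phi\bg$ is unitarily equivalent to the operator $\Delta_\phi$ on $L^2(X,\mu)$ with quadratic form $\int e^\phi|d(e^{-\phi}u)|_H|_g^2\,d\mu$. Expanding in $\phi$ gives
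\begin{equation}\label{eq:lin}
\Delta_\phi=\Delta+\dot\Delta(\phi)+O_{W^2\to L^2}\left(\|\phi\|_{C^2}^2\right).
\end{equation}
With $m=d\mu/d\mathrm{vol}_G$, an integration by parts shows that
\[
\langle\dot\Delta(\phi)u,v\rangle=\int\phi\,\mathcal F(u,v)\,d\mathrm{vol}_G,\qquad\mathcal F(u,v)\coloneqq-\frac m2\left[(\Delta u)\bar v+u\,\Delta\bar v+\Delta(u\bar v)\right].
\]
Smooth cutoffs in $h^2\Delta_G$ are semiclassical pseudo-differential operators. The localization of products and \eqref{eq:norm} thus give, for unit vectors,
\begin{equation}\label{eq:select}
\begin{aligned}
\mathsf P_{0.6/h}\,\mathcal F(u,v)&=O(h^\infty),&&u\in\mathcal V_\pm,\ v\in\mathcal V_0,\\
\mathsf P_{1/h}\,\mathcal F(u,v)&=O(h^\infty),&&u\in\mathcal V_+,\ v\in\mathcal V_-,\\
(1-\mathsf P_{1/h})\,\mathcal F(u,v)&=O(h^\infty),&&u,v\in\mathcal V_0.
\end{aligned}
\end{equation}
Indeed the frequencies in the three cases satisfy $|\tau|\ge0.64$, $|\tau|\ge1.96$ and $|\tau|\le0.68$.

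We call a unit vector $u\in\mathcal V$ a \emph{$\lambda$-quasimode} if $\|(\Delta-\lambda)u\|\le h^{10}$. For two such vectors, \eqref{eq:bern} gives
\begin{equation}\label{eq:F}
\mathcal F(u,v)=-m\left(\lambda+\tfrac12\Delta\right)(u\bar v)+O_{L^2}(h^8).
\end{equation}

\begin{lem}\label{lem:grad}
For small $h$ the following hold.
\begin{enumerate}
\item If $u\in\mathcal V_+$ and $v\in\mathcal V_0$ are $\lambda$-quasimodes and $v$ is real, then
\[
\left\|\mathsf P_{0.6/h}\left[\mathcal F(u,u)-\mathcal F(v,v)\right]\right\|\ge h.
\]
\item If $v,v'\in\mathcal V_0$ are real $\lambda$-quasimodes, then
\[
\left\|\mathsf P_{1/h}\left[\mathcal F(v,v)-\mathcal F(v',v')+2i\mathcal F(v,v')\right]\right\|\ge h.
\]
\end{enumerate}
\end{lem}

\begin{proof}
For (2), let $w=v+iv'$. By \eqref{eq:F}, the bracket is $-m(\lambda+\frac12\Delta)(w^2)+O(h^8)$. Its norm is at least $c\lambda$, since $\Delta\ge0$ and $\|w^2\|_{L^1}=2$. The last line of \eqref{eq:select} gives the claim.

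Suppose that (1) fails along a sequence $h\to0$. We may assume that $(\bg,G)$ converges and that $h\lambda\to E$. Put $r=v^2-|u|^2$ and $F=m(h\lambda+\frac h2\Delta)r$, so that $\|\mathsf P_{0.6/h}F\|=O(h^2)$. Let $\beta\in C_c^\infty(-0.6,0.6)$ be even and equal to $1$ on $[-0.595,0.595]$. Then
\[
\|\beta(h\sqrt{\Delta_G})F\|_{L^\infty}=O(h^{-3/2}\cdot h^2).
\]
By \eqref{eq:norm}, the wavefront set of $(1-\beta(h\sqrt{\Delta_G}))F$ consists of points $\tau a_x$ with $|\tau|>0.58$. It follows that
\begin{equation}\label{eq:small}
\|\chi_h(D)F\|_{L^\infty}\to0,\qquad\forall\chi\in C_c^\infty(-0.58,0.58).
\end{equation}

Let $N_h\ge c>0$ be the maximum of $|u|+|v|$. For $y\in X$, pull back $u/N_h$ and $v/N_h$ by the map $z\mapsto\kappa_y(hz_0,\sqrt hz')$. In these coordinates $h\Delta$ is a family of H\"ormander operators, converging to $\Delta_{\mathbb H}$ with all derivatives of the coefficients. The pulled back functions are bounded by $1$. By \eqref{eq:bern} they solve the eigenvalue equation up to errors that tend to $0$ in $C^\infty_{\mathrm{loc}}$. H\"ormander's estimates \cite{Hor} thus bound them in $C^\infty_{\mathrm{loc}}$, uniformly in $y$ and $h$. In particular $F/N_h^2$ is bounded on $X$.

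Now take for $y$ a point where the maximum $N_h$ is attained. Along a subsequence we get bounded solutions $u_\infty,v_\infty$ of $\Delta_{\mathbb H}w=Ew$, with $|u_\infty(0)|+|v_\infty(0)|=1$. For $\chi\in C_c^\infty(\mathbb R)$, the operator \eqref{eq:avg} becomes a convolution in $z_0$, and we may pass to the limit in it by dominated convergence. The vertical spectra of $u_\infty$ and $v_\infty$ hence lie in $[0.98,1.02]$ and $[-0.34,0.34]$. With $r_\infty=v_\infty^2-|u_\infty|^2$, the limit of \eqref{eq:small} is
\[
(\Delta_{\mathbb H}+2E)\,\chi(D)r_\infty=0,\qquad\forall\chi\in C_c^\infty(-0.58,0.58).
\]
By the maximum principle, $\Delta_{\mathbb H}+2E$ is injective on bounded functions. So $\chi(D)r_\infty=0$, and Lemma \ref{lem:model} gives the contradiction $u_\infty=v_\infty=0$.
\end{proof}

\subsection{The nearly double eigenvalues}

\begin{prop}\label{prop:doublets}
There is an absolute constant $n_0$ such that the following holds for $n\ge n_0$ and all $h$ small enough in terms of $\mathcal C$ and $n$. Let $(\bg,G)\in\mathcal C$ and
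\[
\phi=h^{8n}\,\Xi_{0.6/h}+h^{12n}\,\Xi_{1/h},
\]
with independent noises. With probability at least $1-h$, for every smooth $\phi'$ with $\sup|\phi'|\le h^{16n}$, the eigenvalues $\lambda_j$ of $e^{\phi+\phi'}\bg$ satisfy
\[
\Bigg|\sum_{j\in\mathcal E}\psi(h\lambda_j)e^{-it\lambda_j}-2\,\mathcal T_h^{\bg}(t)\Bigg|\le1+t,\qquad\forall t>0.
\]
Here $\mathcal E$ is the set of $j$ with $|\lambda_j-\lambda_k|\le h^{14n}$ for some $k\ne j$.
\end{prop}

\begin{proof}
We discard the event, of probability $O(h^\infty)$, that one of the Gaussians exceeds $1/h$ in modulus. Then
\begin{equation}\label{eq:size}
\|\phi\|_{C^r}\le C_rh^{8n-5-r}.
\end{equation}
Let $A$ be the compression of $\Delta+\dot\Delta(\phi)$ to $\mathcal V$. By \eqref{eq:lin}, the gaps at the ends of $I$ and the perturbation theory of an isolated group of eigenvalues \cite{Kato}, the eigenvalues of $\Delta_\phi$ in $I$ agree with those of $A$ up to $h^{16n-C}$. By the min-max principle, $\phi'$ changes each eigenvalue by a factor between $e^{-3\sup|\phi'|}$ and $e^{3\sup|\phi'|}$. So the same approximation holds for the $\lambda_j$ in $I$.

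Let $A_+,A_0,A_-$ be the diagonal blocks of $A$ in \eqref{eq:dec}. They are affine in the Gaussians. As $A$ is real, so is $A_0$, while $A_-=\overline{A_+}$ has the same eigenvalues as $A_+$. By \eqref{eq:select}, the block between $\mathcal V_+$ and $\mathcal V_-$ is $O(h^\infty)$. Up to $O(h^\infty)$, only the second noise contributes to the blocks between $\mathcal V_\pm$ and $\mathcal V_0$. These blocks therefore have norm at most $h^{12n-C}$. For large $n$, two unit eigenvectors of diagonal blocks whose eigenvalues are within $h^{9n}$ of each other are $\lambda$-quasimodes for a common $\lambda$.

First condition on the second noise, and apply Lemma \ref{lem:spacing} to $h^{-8n}(A_+\oplus A_0)$ with $\varepsilon=h^n$ and $M=h^{-C}$. The eigenvectors of $A_0$ may be taken real. As there are $O(h^{-3})$ modes $e_k$, Lemma \ref{lem:grad}(1) shows that a close pair of eigenvalues, one from each block, produces the event of Lemma \ref{lem:spacing}. Outside an event of probability $h^{n-C}$ we get
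\begin{equation}\label{eq:sep1}
\operatorname{dist}(\operatorname{Spec}A_+,\operatorname{Spec}A_0)\ge h^{9n}.
\end{equation}
Next condition on the first noise, and apply Lemmas \ref{lem:spacing} and \ref{lem:grad}(2) to $h^{-12n}A_0$ in the same way. Outside another event of probability $h^{n-C}$,
\begin{equation}\label{eq:sep2}
\text{the eigenvalues of }A_0\text{ are simple and at least }h^{13n}\text{ apart.}
\end{equation}

If the diagonal blocks of a Hermitian $2\times2$ block matrix have spectra at distance $\eta$, then removing its off-diagonal block $Z$ moves the ordered eigenvalues by at most $\|Z\|^2/\eta$ \cite{Mat}. We apply this to the blocks $A_+\oplus A_-$ and $A_0$, using \eqref{eq:sep1}. It follows that the $\lambda_j$ in $I$ agree, with multiplicity and up to $h^{15n-C}$, with the eigenvalues of $A_+\oplus A_+\oplus A_0$.

Those $\lambda_j$ that come from $A_+\oplus A_+$ have a neighbor within $2h^{15n-C}<h^{14n}$. By \eqref{eq:sep1} and \eqref{eq:sep2}, those that come from $A_0$ have no neighbor within $\frac12h^{13n}$. Thus $\mathcal E$ selects exactly the former. Finally $A_+$ is within $h^{8n-C}$ of the compression of $\Delta$ to $\mathcal V_+$. Hence the sum in the proposition is
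\[
2\tr\left[\Pi\,\psi(h\Delta)e^{-it\Delta}\right]+O\left((1+t)h^{8n-C}\right),
\]
and \eqref{eq:T} finishes the proof.
\end{proof}

\section{Recovery of the periods}\label{sec:proofs}

We first record the usual transversality argument for closed orbits, in measure theoretic form.

\begin{lem}\label{lem:simple}
For every $\bg$, the Reeb flow of $e^f\bg$ is almost surely simple.
\end{lem}

\begin{proof}
Fix $f_0$ and a primitive orbit $\gamma$ of $e^{f_0}a$. Vary $f_0$ in the direction of a function $u$ supported in a Darboux flow box around a point of $\gamma$. To first order, the return map is composed with the Hamiltonian flow of $\pm\int u\,dz_0$, which is an arbitrary function near the fixed point. So every variation of the $1$-jet of the area preserving return map occurs. The span of the $e_k$ is dense. Hence finitely many $e_k$ achieve this, and they do so for all $f$ near $f_0$ and all points near $\gamma$.

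Freeze the other coefficients of $f$. The pairs consisting of a parameter and a nearby fixed point form a manifold with the dimension of the parameter space. On it, the linearized return map is a submersion to $SL_2(\mathbb R)$. The pairs for which it has a root of unity as an eigenvalue thus form a null set, and their projection to the parameter space is null as well. Countably many such neighborhoods cover all pairs $(f,\gamma)$. By Fubini's theorem, all orbits are almost surely non-degenerate.

The period of a non-degenerate orbit is a smooth function of $f$, with differential $u\mapsto\int_\gamma u\,dt$. The ratio of the periods of two distinct primitive orbits therefore has non-zero differential. By the same covering argument, all these ratios are almost surely irrational.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $\mathcal K$ as an increasing union of compact sets $\mathcal K_n$. Given $h_{n-1}$, consider the pairs $(e^u\bg,G)$, where $\bg\in\mathcal K_n$, the metric $G=g\oplus a^2$ is that of $\bg$, and
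\[
u\in\operatorname{span}\{e_k\,|\,\nu_k\le1/h_{n-1}\},\qquad\sup|u|\le\tfrac1{100}.
\]
The closure $\mathcal C_n$ of this set is compact and satisfies \eqref{eq:norm}. For $n\ge n_0$, let $\Theta_n(h_{n-1})$ be so small that Proposition \ref{prop:doublets} applies to $\mathcal C_n$ and $n$ whenever $h\le\Theta_n(h_{n-1})$. For $n<n_0$ put $\Theta_n=1$.

Fix $\bg\in\mathcal K$ and let $f_n=\phi_1+\ldots+\phi_n$. For large $n$, on the event $\sup|f_{n-1}|\le\frac1{100}$, we apply Proposition \ref{prop:doublets} to the structure $e^{f_{n-1}}\bg$ and the independent perturbation $\phi_n$. The probability of failure is at most $h_n$, which is summable. By the Borel--Cantelli lemma, almost surely there are only finitely many failures, and the bound \eqref{eq:size} holds for $\phi_n$ for all large $n$.

Take such an outcome, with $\sup|f|<\frac1{100}$ and with the conclusion of Lemma \ref{lem:simple}. For large $n$ we have $\sup|f_{n-1}|\le\frac1{100}$. Since $h_{n+1}\le h_n^3$, we also have $\sup|f-f_n|\le h_n^{16n}$. With $\phi'=f-f_n$, the eigenvalues of $e^f\bg$ thus satisfy
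\[
\Bigg|\sum_{j\in\mathcal E_n}\psi(h_n\lambda_j)e^{-it\lambda_j}-2\,\mathcal T_{h_n}^{e^{f_{n-1}}\bg}(t)\Bigg|\le1+t,\qquad\forall t>0.
\]
Moreover $f_{n-1}\to f$ in $C^\infty$, and $\|f-f_{n-1}\|_{C^3}=o(h_n)$ by \eqref{eq:size}. Multiplying by $h_n/2$ and applying Corollary \ref{cor:trace} gives \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:def}]
We claim that, for each $t$ and $s$,
\begin{equation}\label{eq:invariance}
\mathcal T_h^{\bg_s}(t)=\mathcal T_h^{\bg_0}(t)+O(h^\infty).
\end{equation}
Fix a large $N$. Divide the common spectrum into clusters, by cutting at each gap longer than $h^N$. The clusters that meet $h^{-1}\spt\psi$ have width $O(h^{N-4})$ and lie in $[0.98/h,1.02/h]$. Let $\mathsf E_s$ be the spectral projector of $\bg_s$ for one of them, and put
\[
d(s)\coloneqq\tr\left[\chi(hD_s)\mathsf E_s\right].
\]
By Lemma \ref{lem:loc}, $d(s)=\tr[\mathsf E_s\Pi_s\mathsf E_s]+O(h^\infty)$. By \eqref{eq:cluster}, the operator $\mathsf E_s\Pi_s\mathsf E_s$ is idempotent up to $O(h^\infty)$. Thus $d(s)$ is within $O(h^\infty)$ of an integer, uniformly in $s$ and in the cluster.

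The function $d$ is also continuous. Indeed, if $s_i\to s$, the subelliptic estimates show that orthonormal eigenbases of the cluster converge in $C^\infty$, along a subsequence, to such a basis for $\bg_s$. Furthermore $\chi(hD_s)$ is an average along the Reeb flow, which depends continuously on $s$. For small $h$, the integer nearest to $d(s)$ is therefore independent of $s$.

Up to $O(h^{N-8})$, the trace $\mathcal T_h^{\bg_s}(t)$ is the sum of these integers, each multiplied by the value of $\psi(h\lambda)e^{-it\lambda}$ at a point of its cluster. As $N$ is arbitrary, \eqref{eq:invariance} follows.

Now apply Corollary \ref{cor:trace} with a constant sequence of structures. If $t$ is a period of $\bg_0$, then $h|\mathcal T_h^{\bg_s}(t)|$ has a non-zero limit by \eqref{eq:invariance}, and so $t$ is a period of $\bg_s$. If the flow of $\bg_1$ is simple too, the limit of $h|\mathcal T_h^{\bg_0}(t)|$ computes the function $\mathcal A$ of both structures.
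\end{proof}

\end{document}
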